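\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title{Closed negatively curved orbifolds without finite manifold covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Selberg's lemma fails for cocompact isometry groups of negatively
curved Hadamard manifolds. For every even $n\geq 12$ and every $\varepsilon>0$
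we construct a closed Riemannian $n$-orbifold with sectional curvature in
$[-4-\varepsilon,-1]$ which is not finitely covered by a manifold. Its singular
points are isolated and have order $3$. We deduce that its universal cover,
although cocompact, covers no closed manifold. The orbifold is built around a
union of complex hyperbolic surfaces, whose finite coverings are controlled by
a teardrop mapping to a Galois conjugate of this union.
\end{abstract}

\section{Introduction and statements}

Let $H$ be a Hadamard manifold, that is, a complete simply connected Riemannian
manifold of non-positive sectional curvature, and let $\Pi$ be a finitely
generated discrete group of isometries of $H$. The finite manifold covers of
the orbifold $\Pi\backslash H$ correspond to the torsion-free subgroups of
finite index in $\Pi$. If $H$ is a symmetric space, such subgroups exist by
Selberg's lemma \cite{Sel}. Margulis asked whether the lemma extends to general
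Hadamard manifolds, and M.~Kapovich \cite{Kap} gave negatively curved
counterexamples. His groups have finite subgroups of unbounded order, which
cannot happen when $\Pi\backslash H$ is compact. This article settles the
cocompact case of the question in negative curvature.

The main statement is:

\begin{theorem}\label{main}
Let $n\geq 12$ be even and let $\varepsilon>0$. There exist an $n$-dimensional
Hadamard manifold $H$ with sectional curvature in $[-4-\varepsilon,-1]$ and a
discrete cocompact group $\Pi$ of isometries of $H$ which is not virtually
torsion-free. More precisely, $\Pi\backslash H$ has finitely many singular
points, all with local group $\Z/3\Z$, and some element of order $3$ belongs to
every finite index subgroup of $\Pi$.
\end{theorem}

We know of no earlier example of a closed negatively curved Riemannian orbifold
without a finite manifold cover, in any dimension and with any pinching.

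Torsion which persists in all finite index subgroups occurs for lattices in
non-linear Lie groups, by work of Deligne \cite{De} and Raghunathan \cite{Rag}.
That torsion is central and acts trivially on the symmetric space, whereas our
actions are effective. The closest earlier result is the recent construction by
OpenAI \cite{OAI} of a hyperbolic group which is not residually finite; see
also \cite{LM,ST}. By a theorem of I.~Kapovich and Wise \cite{KW}, it implies
that some hyperbolic group is not virtually torsion-free. These arguments start
from singular $2$-complexes and do not provide actions on Riemannian manifolds.
Our proof does not use them.

Theorem \ref{main} has a consequence which involves the manifold alone:

\begin{corollary}\label{noquotient}
The manifold $H$ has cocompact isometry group, but it is not isometric to the
universal cover of any closed Riemannian manifold.
\end{corollary}

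Most of the work goes into the following convex cocompact version.

\begin{theorem}\label{open}
Let $m\geq 6$ and $0<\varepsilon<1$. There is a complete connected Riemannian
orbifold $\widehat W$ of dimension $2m$, with sectional curvature in
$(-4-\varepsilon,-1+\varepsilon)$, such that:
\begin{enumerate}
\item it has finitely many singular points, all with local group $\Z/3\Z$, and
one of these local groups dies in every finite quotient of the orbifold
fundamental group $\pi_1(\widehat W)$;
\item outside a compact set it is isometric to
$\big((r_1,\infty)\times\Sigma,\ dr^2+e^{2r}h\big)$, where $(\Sigma,h)$ is a
closed connected Riemannian manifold and $\pi_1(\Sigma)\to\pi_1(\widehat W)$ is
an isomorphism.
\end{enumerate}
\end{theorem}

Theorem \ref{main} follows by capping off the end of $\widehat W$ with
Ontaneda's Riemannian hyperbolization \cite{On}.

Theorem \ref{open} relies on a phenomenon found by Serre \cite{Se}: Galois
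conjugate varieties have the same finite coverings, while their fundamental
groups may differ (see \cite{MS,Sto} for locally symmetric examples). We glue
copies of a complex hyperbolic surface along totally geodesic curves, so that
certain polygons in these copies assemble into a teardrop, a sphere with one
cone point. The cone point cannot be unwrapped in any covering. Then we apply
an automorphism of $\C$. This preserves the statement about \emph{finite}
coverings, but it moves the corners of each polygon arbitrarily far apart. There
is then enough room to thicken the union of the surfaces to a negatively curved
orbifold, by spreading all gluing errors over long distances, as Gromov and
Thurston did in \cite{GT}.

\begin{remark}
For our groups the constant $4$ cannot be lowered. They contain cocompact
lattices of $PU(2,1)$, and by \cite{He,YZ} such a lattice does not act properly
by isometries on a Hadamard manifold with curvature in $(-4,-1]$. We do not
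know whether there are strictly quarter-pinched examples of another kind.
\end{remark}

Section \ref{ball} constructs the union of surfaces and studies its finite
coverings. Section \ref{thick} thickens it and proves Theorem \ref{open}.
Section \ref{closing} deduces Theorem \ref{main} and Corollary
\ref{noquotient}.

Throughout, $\HH^m$ is the complex hyperbolic space of negative lines in
$\C^{m,1}$, with sectional curvature in $[-4,-1]$. We put $\zeta=e^{2\pi i/5}$
and fix $\sigma\in{\rm Aut}(\C)$ with $\sigma(\zeta)=\zeta^2$. The conjugate of
a complex variety $V$ is written $V^\sigma$, and similarly for points and
subvarieties. Morphisms keep their names under conjugation. If an automorphism
has the eigenvalue $\lambda$ at a fixed point, then it has the eigenvalue
$\sigma(\lambda)$ at the conjugate point.

\section{Ball quotients and their Galois conjugates}\label{ball}

\subsection{Preliminaries}

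Let $S=\overline M_{0,5}$ be the moduli space of stable rational curves with
marked points $x_1,\dots,x_5$. Its boundary consists of ten lines $D_{kl}$,
where $x_k$ and $x_l$ collide. Two of them cross exactly when their pairs of
indices are disjoint. Forgetting $x_k$ defines a morphism
$f_k:S\to\overline M_{0,4}=\PP^1$. It maps each $D_{kl}$ isomorphically onto
$\PP^1$, sending the three crossing points to $0,1,\infty$, and it contracts
each of the other six lines to one of $0,1,\infty$. These objects, and the
action of the symmetric group $\mathfrak S_5$ on $S$, are defined over $\Q$.

We need the case $\mu=(\frac25,\frac25,\frac25,\frac25,\frac25)$ of the theory
of Deligne and Mostow \cite{DM,Mo}; see also \cite{Hi,YY}.

\begin{theorem}\label{dm}
The surface $S$, with orbifold order $5$ along each $D_{kl}$, is the quotient
of $\HH^2$ by a cocompact lattice $\Gamma\subset PU(2,1)$. The lifts of the
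elements of $\mathfrak S_5$ form a lattice $\Gamma^+\supset\Gamma$, which is
the image of a subgroup $\widehat\Gamma\subset U(2,1)$ conjugate into
$GL(3,\Z[\zeta])$.
\end{theorem}

The preimage of the boundary in $\HH^2$ is a union of complex geodesics, called
\emph{mirrors}. Each is the fixed set of a complex reflection in $\Gamma$ with
angle $2\pi/5$. Two distinct mirrors which meet are orthogonal, and their
reflections commute. The kernel of $\widehat\Gamma\to\Gamma^+$ consists of units
of $\Z[\zeta]$ of modulus one, so its order divides $10$.

By a \emph{level} we mean a torsion-free finite index subgroup
$\Gamma'\subset\Gamma$ which is normal in $\Gamma^+$. It defines a smooth
projective surface $X=\Gamma'\backslash\HH^2$ with an action of
$A=\Gamma^+/\Gamma'$. The images of the mirrors are smooth curves in $X$, called
\emph{branch curves}. The conjugate $X^\sigma$ is a Galois covering of $S$ with
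the same ramification, to which $\mathfrak S_5$ lifts. Hence
$X^\sigma=\Gamma^\sigma\backslash\HH^2$ for a level $\Gamma^\sigma$, and
$A\cong\Gamma^+/\Gamma^\sigma$. The map $\Gamma'\mapsto\Gamma^\sigma$ is a
permutation of the set of levels which preserves inclusions. Thus
$\Gamma^\sigma$ lies in any prescribed level once $\Gamma'$ is small enough.

Similarly, $\PP^1$ with order $5$ at $0,1,\infty$ is the quotient of $\HH^1$ by
the triangle group $T$ of type $(5,5,5)$. The points of $\HH^1$ above
$0,1,\infty$ are the vertices of a tiling by triangles. The map $f_k$ sends each
meridian of the boundary of $S$ to a meridian or to a trivial loop. So it
induces a homomorphism $\Gamma\to T$ and an equivariant holomorphic map
$\HH^2\to\HH^1$, both denoted by $f_k$.

\subsection{A pentagon and a hexagon}

Let $P$ be the closure in $S$ of the set of real configurations with cyclic
order $x_1,\dots,x_5$. It is a pentagon. Each side lies on a line $D_{kl}$ and
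is the real arc which joins two of its crossing points and avoids the third.
We call such sides \emph{short}.

Compactify the upper half-plane to a hexagon $Q$, by adding the intervals
$(0,1)$, $(1,\infty)$, $(-\infty,0)$ and a half-circle of directions at each of
$1,\infty,0$. The map
\[
w\longmapsto (x_1,\dots,x_5)=(w,\bar w,0,1,\infty)
\]
extends continuously to $Q\to S$. The sides are mapped successively into
\begin{equation}\label{sides}
D_{12},\quad D_{35},\quad D_{12},\quad D_{34},\quad D_{12},\quad D_{45}.
\end{equation}
The three sides on $D_{12}$ are short, and we call the others \emph{long}. The
line $D_{45}$ has the coordinate $x_1/x_2$, with crossing points $0,1,\infty$,
and the long side on it runs once around the unit circle, from $1$ to $1$. The
permutation $c=(345)$ acts on $Q$ as a rotation of order $3$ about the
\emph{centre} $\eta=e^{i\pi/3}$, and $(12)(34)$ acts as the reflection
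$w\mapsto 1-\bar w$.

The interiors of $P$ and $Q$ avoid the boundary of $S$. So the two maps lift
continuously to $\HH^2$, and each side goes into a mirror. We fix such lifts.
\emph{The endpoints of each lifted side are distinct.} This is clear for a short
side. A long side crosses two adjacent triangles of the tiling of its mirror,
and joins the two vertices opposite to their common edge.

Given a level, we project these lifts to $X$. Each side is then carried by a
branch curve. The group $\mathfrak S_5$ is transitive on the oriented real arcs
of the above kind, the group $\langle c,(12)(34)\rangle$ is transitive on the
oriented long sides, and $\Gamma/\Gamma'$ is transitive on the lifts of a side.
Therefore \emph{any oriented side in $X$ is mapped onto any other oriented side
of the same type by an element of $A$}.

Let $z\in A$ be the lift of $c$ which fixes the image of the centre of $Q$. It
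has order $3$, and the map $Q\to X$ intertwines the rotation of $Q$ with $z$.
Let $\Gamma^\sigma_z\subset\Gamma^+$ be the preimage of
$\langle z\rangle\subset\Gamma^+/\Gamma^\sigma$. For each of the two polygons,
we call \emph{marked curves} the conjugates in $X^\sigma$ of the branch curves
carrying its sides, and \emph{nodes} the conjugates of its corners.

The next statement contains the arithmetic part of the construction. It will be
proved in Section \ref{prooffar}.

\begin{proposition}\label{far}
For every $R>0$ there is a level with the following properties.
\begin{enumerate}
\item The injectivity radius of $X^\sigma$ exceeds $R$. Two distinct mirrors
above the marked curves of the same polygon either are more than $R$ apart, or
belong to consecutive sides and meet at a point above the corresponding node.
\item The fixed points of $z$ in $X^\sigma$ are more than $R$ away from the
marked curves of $Q$.
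\item The group $\Gamma^\sigma_z$ lifts isomorphically to $\widehat\Gamma$, in
such a way that $\Gamma^\sigma$ lifts to a normal subgroup. The stabilizer in
$\Gamma^\sigma$ of a mirror acts trivially on the line of $\C^{2,1}$ orthogonal
to this mirror.
\item Each element of finite order in $\Gamma^\sigma_z$ above $z$ has a single
fixed point in $\HH^2$. Its eigenvalue $\lambda$ on the corresponding line of
$\C^{2,1}$ does not depend on the element.
\end{enumerate}
\end{proposition}

\subsection{A teardrop of surfaces and its finite coverings}

We first tile a sphere. Take three points $u_1,u_2,u_3$, a loop at $u_1$
bounding a monogon, and two edges from $u_1$ to $u_2$ which form a triangle with
the loop. Divide the remaining bigon into two triangles by a path $u_1u_3u_2$.
The three vertices have degrees $5$, $3$ and $2$.

Now truncate the vertices. What remains of the old edges is called long, and
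the new edges are called short. We get one bigon and three hexagons, whose sides
are alternately long and short, and three holes with $5$, $3$ and $2$ short
sides. Fill the first hole with a pentagon. Cone off the other two and put a
vertex in the middle of each radial edge; this divides them into five pentagons
in all. Replace each of these five by a dodecahedron with one open face
removed, that is, by a disc made of eleven pentagons. All edges inside the holes
are called short.

We obtain a cell decomposition $\Delta$ of the sphere in which every closed face
is embedded and \emph{every vertex has degree $3$, $4$ or $6$}. It does not
depend on $R$. We denote its bigon by $t_0$.

Choose a level as in Proposition \ref{far}. Identify each pentagon of $\Delta$
with $P$, each hexagon with $Q$, and $t_0$ with $Q/\langle c\rangle$, respecting
the types of the sides. To a face $t$ we associate a separate copy of
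\[
X_t=X^\sigma\quad (t\neq t_0),\qquad X_{t_0}=X^\sigma/\langle z\rangle .
\]
By Proposition \ref{far}, $X_t$ contains an embedded marked curve $C_e$ for each
edge $e$ of $t$ and a node $y_v$ for each vertex $v$ of $t$. These curves avoid
the singular points and meet only at the nodes, as the edges of $t$ do.

Each edge $e$ of $\Delta$ lies in two faces, so it determines two oriented sides
in $X$ of the same type (for $t_0$, pick one of the three sides of $Q$ above
$e$). Choose an element of $A$ taking one to the other, and use its action on
$X^\sigma$ to identify the two copies of $C_e$. This is an algebraic isometry
which matches the nodes. Let $Y$ be the union of the $X_t$, glued in this way.
Let $y_0\in X^\sigma$ be the conjugate of the centre of $Q$. It gives a singular
point of $X_{t_0}$.

A \emph{finite covering of $Y$} consists of finite unramified coverings
$E_t\to X^\sigma$ and $E_e\to C_e$, finite sets $E_v$, a lift $\tilde z$ of $z$
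to $E_{t_0}$ with $\tilde z^3=1$, and compatible identifications of the
restrictions of these coverings for all incidences $v\in e\subset t$. For
$t=t_0$ the restrictions are those of $E_{t_0}/\langle\tilde z\rangle$.

\begin{proposition}\label{teardrop}
In every finite covering of $Y$, the automorphism $\tilde z$ fixes all the
points above $y_0$.
\end{proposition}

\begin{proof}
By Riemann's existence theorem all these data are algebraic, so we may conjugate
them by $\sigma^{-1}$. We get data of the same kind over $X$ and its branch
curves, for which we keep the notation. Each oriented edge $e$ of $\Delta$, from
$v$ to $v'$, is now realized by a path in the corresponding curve, the same for
both adjacent faces. Lifting this path gives a bijection $E_v\to E_{v'}$.

The composite of these bijections around a face $t\neq t_0$ is the identity,
since the corresponding loop in $X$ bounds the polygon $P$ or $Q$. The faces
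other than $t_0$ form a disc. Hence the composite around $t_0$ is the identity
too.

On the other hand, the pull-back of $E_{t_0}$ to $Q$ is a product $Q\times E_0$,
where $E_0$ is the fibre above the centre. The automorphism $\tilde z$ acts on
it by the rotation of $Q$ and by a permutation $\pi$ of $E_0$. The composite
around $t_0$ is conjugate to $\pi^{\pm1}$. So $\pi$ is trivial, and we conclude
by applying $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{far}}\label{prooffar}

Below, $T'$ denotes a torsion-free characteristic subgroup of finite index in
$T$, and $B=T'\backslash\HH^1$. The following lemma is the source of the large
distances.

\begin{lemma}\label{curve}
Let $x\neq x'$ be vertices of the tiling of $\HH^1$, and let $R>0$. If $T'$ is
small enough, the conjugates of the images of $x$ and $x'$ in $B$ are more than
$R$ apart in $B^\sigma$.
\end{lemma}

\begin{proof}
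Covering maps do not increase distances, so it suffices to find one
torsion-free normal subgroup of finite index with this property.

The group $T$ is generated by rotations $a_1,a_2,a_3$ through $2\pi/5$ with
$a_1a_2a_3=1$. It lifts to $SL(2,\R)$, with each $a_i$ of trace
$\tau=-2\cos\frac{\pi}{5}=\zeta^2+\zeta^{-2}$. This lift is conjugate to the
subgroup of $SL(2,\Z[\zeta])$ generated by
\[
\begin{pmatrix}\zeta^2&1\\0&\zeta^{-2}\end{pmatrix},\qquad
\begin{pmatrix}\zeta^2&0\\ \tau-\tau'&\zeta^{-2}\end{pmatrix},
\qquad\text{where }\tau'=\zeta+\zeta^{-1}.
\]
Represent each $\gamma\in T$ by a word in $a_1,a_2$. By Fricke's identities
there is $P_\gamma\in\Z[t]$ such that this word has trace $P_\gamma(t)$ in
$SL(2)$ over any commutative ring, whenever $a_1$, $a_2$ and $a_1a_2$ all have
trace $t$. Since $|\tau'|<2$ and $3\tau'^2-\tau'^3<4$, the value $t=\tau'$ is
realized in $SU(2)$. Hence
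\begin{equation}\label{bounded}
|P_\gamma(\tau')|\leq 2\quad\text{for all }\gamma\in T.
\end{equation}
Let $a,a'\in T$ be the rotations through $2\pi/5$ about $x,x'$, and put
$\gamma=aa'^{-1}$. If $d>0$ is the distance from $x$ to $x'$, measured in
curvature $-1$, then
\begin{equation}\label{large}
\tr\gamma=2\cos^2\tfrac{\pi}{5}+2\sin^2\tfrac{\pi}{5}\,\cosh d>2 .
\end{equation}
For an integer $N\geq3$, let $G$ be the image of $T$ in $SL(2,\Z[\zeta]/N)$, and
let $B_N\to\PP^1$ be the corresponding $G$-covering. Its conjugate is the
$G$-covering defined by some epimorphism $\varphi:T\to G$. An element of $G$
which rotates $B_N$ through $2\pi/5$ about a point rotates $B_N^\sigma$ through
$4\pi/5$ about the conjugate point. So $\varphi(a_i)$ is conjugate to the
reduction of $a_i^3$, whose trace is $\tau'$. It follows that
$\tr\varphi(\gamma_1)\equiv P_{\gamma_1}(\tau')\pmod N$ for all $\gamma_1\in T$.

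Suppose that our two points of $B_N^\sigma$ are at distance at most $R$. Lift
them to vertices at distance at most $R$, and let $b,b'\in T$ be the rotations
through $4\pi/5$ about these. Then $\varphi(b),\varphi(b')$ are the reductions
of $a,a'$. For $\gamma_1=bb'^{-1}$ we get
\[
\tr\gamma-P_{\gamma_1}(\tau')\equiv 0\pmod N .
\]
The element $\gamma_1$ lies in one of finitely many conjugacy classes, which
depend only on $R$. So the left side ranges over a finite subset of $\Z[\zeta]$
independent of $N$. It is non-zero by \eqref{bounded} and \eqref{large}. This is
a contradiction for large $N$.
\end{proof}

\begin{lemma}\label{once}
Let $\Gamma''$ be a level. If $T'$ is small enough, then
$\Gamma'=\Gamma''\cap\bigcap_k f_k^{-1}(T')$ is a level for which $f_k:X\to B$
is an isomorphism on every branch curve above $D_{kl}$, for all $k\neq l$. In
particular, two distinct branch curves of $X$ meet in at most one point.
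\end{lemma}

\begin{proof}
Conjugation by $\Gamma^+$ permutes the homomorphisms $f_k$ up to automorphisms
of $T$. As $T'$ is characteristic, $\Gamma'$ is a level.

Let $\Lambda\subset\Gamma$ be the stabilizer of a mirror above $D_{kl}$. Both
$f_k$ and $f_l$ identify $T$ with the quotient of $\Lambda$ by the reflections
in this mirror. For $j\neq k,l$ the group $f_j(\Lambda)$ fixes a point, so it is
finite. Therefore
\[
\Lambda_0=\Lambda\cap\Gamma''\cap\bigcap_{j\neq k,l}\ker f_j
\]
has finite index in $\Lambda$. We require that $T'\subset f_k(\Lambda_0)$; up to
conjugacy these are finitely many conditions. If $\gamma\in\Lambda_0$ and
$f_k(\gamma)\in T'$, then $f_l(\gamma)\in T'$, because $T'$ is characteristic.
So $\gamma\in\Gamma'$. Thus $f_k(\Lambda\cap\Gamma')=T'$, which is the first
claim. The second follows because $f_k$ contracts every branch curve which
crosses a branch curve above $D_{kl}$.
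\end{proof}

\begin{lemma}\label{fixed}
If $T'$ is small enough in Lemma \ref{once}, then all fixed points of $z$ in $X$
lie above the point $(\eta,\bar\eta,0,1,\infty)$ of $M_{0,5}$.
\end{lemma}

\begin{proof}
The permutation $c$ acts on $\PP^1$ as a rotation with fixed points
$\eta,\bar\eta$, and $f_1,f_2:S\to\PP^1$ are equivariant. The lifts to $\HH^1$
of the powers of this rotation form a triangle group
$T^+=\langle b_1,b_2\mid b_1^3,\,b_2^3,\,(b_1b_2)^5\rangle$, where $b_1$ and
$b_2$ rotate about points above $\eta$ and $\bar\eta$. We require $T'$ to lie in
the kernel of the homomorphism
\[
T^+\to\mathfrak S_6,\qquad b_1\mapsto(123),\qquad b_2\mapsto(142)(356).
\]
Then $b_1^{\pm1}$ is not conjugate to $b_2^{\pm1}$ in $T^+/T'$. So no lift of
$c$ to $B$ has fixed points above both $\eta$ and $\bar\eta$.

For $k=1,2$ the map $f_k:X\to B$ intertwines $z$ with such a lift. Hence the
coordinates $x_1$ and $x_2$ are constant on the fixed set of $z$. Their values
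are those at the centre of $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
Let $\widehat\Gamma(3)$ be the kernel of reduction modulo $3$. It is normal in
$\widehat\Gamma$, and no eigenvalue of its elements is a root of unity other
than $1$. In particular it embeds in $\Gamma^+$. Choose $\Gamma''$ so small
that, for every level $\Gamma'\subset\Gamma''$, the group $\Gamma^\sigma$ lies
in the image of $\widehat\Gamma(3)$, and its non-trivial elements move every
point by more than $4R$. Choose $T'$ and $\Gamma'$ as in Lemmas \ref{once} and
\ref{fixed}. For each lifted side of $P$ or $Q$, lying above $D_{kl}$, the
images of its endpoints under $f_k$ are two distinct vertices, and likewise for
$f_l$. We also require $T'$ to satisfy Lemma \ref{curve}, with the constant
$2R$, for these finitely many pairs.

(1) Consider two non-consecutive sides of a polygon. If they are separated by a
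single side, lying above $D_{kl}$, then $f_k$ contracts their curves to the
images of the endpoints of that side. Otherwise they are opposite sides of $Q$.
Up to the rotation, they are the first and the fourth in \eqref{sides}. Since
$f_5$ contracts $D_{12}$ and $D_{34}$, it contracts their curves to the images
of the endpoints of the side above $D_{35}$. By the Schwarz lemma the maps
$f_k:X^\sigma\to B^\sigma$ do not increase distances. So in all cases the two
marked curves are more than $2R$ apart.

Now let two mirrors be at distance at most $R$, with reflections
$b,b'\in\Gamma$. If they lie above the same marked curve, then $b^{-1}b'$
belongs to $\Gamma^\sigma$ and moves some point by at most $2R$. So it is
trivial, and the mirrors coincide. If they lie above consecutive marked curves,
then $[b,b']$ belongs to $\Gamma^\sigma$, because these curves meet. It moves
some point by at most $4R$, so it is trivial. Then $b$ and $b'$ generate a
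finite group, and the mirrors meet. By Lemma \ref{once} they meet above the
node.

(2) If a fixed point of $z$ were within $R$ of a marked curve $C$, then the
non-consecutive marked curves $C$ and $zC$ would be within $2R$ of each other.

(3) Lift $\Gamma^\sigma$ into $\widehat\Gamma(3)$; this lift is normal in
$\widehat\Gamma$. Since $z$ has a fixed point,
$\Gamma^\sigma_z=\Gamma^\sigma\rtimes\Z/3\Z$. The kernel of
$\widehat\Gamma\to\Gamma^+$ is central of order prime to $3$, so every element
of order $3$ in $\Gamma^+$ has a unique lift of order $3$. This gives the lift
of $\Gamma^\sigma_z$. The stabilizer of a mirror in $\widehat\Gamma$ has a
finite index subgroup which maps onto $T$ with finite kernel. So all its
characters have finite image. The character by which it acts on the orthogonal
line is therefore trivial on its intersection with $\widehat\Gamma(3)$.

(4) By Lemma \ref{fixed}, the fixed points of $z$ in $X^\sigma$ lie above a
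single point of $M_{0,5}$; in particular they are isolated. The group $\Gamma$
acts simply transitively on the points of $\HH^2$ above this point. Hence the
elements in question are conjugate under $\Gamma$. They have order $3$, and
their lifts of order $3$ are conjugate in $\widehat\Gamma$, by uniqueness.
\end{proof}

\section{Proof of Theorem \ref{open}}\label{thick}

We fix $m\geq6$. The construction depends on an integer $D\geq10$, which will
tend to infinity, and on a number $\rho>10D$, which will be chosen much larger
than $D$. We use the space $Y$ of Section \ref{ball} with $R=5\rho$.

\subsection{Local models}

We attach to each cell $s$ of $\Delta$ a complex hyperbolic orbifold
$(M_s,g_s)$ of complex dimension $m$.

\emph{Faces.} Write $\C^{m,1}=\C^{2,1}\oplus\C^{m-2}$. Let $\Gamma^\sigma_z$ act
on the first summand through its lift to $\widehat\Gamma$. On the second, let
$\Gamma^\sigma$ act trivially and let $z$ act by a cube root of unity different
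from $\lambda$. Put
\[
M_t=\Gamma^\sigma\backslash\HH^m\quad(t\neq t_0),\qquad
M_{t_0}=\Gamma^\sigma_z\backslash\HH^m .
\]
Then $X_t$ is totally geodesic in $M_t$, and we denote by $d_t$ the distance to
it. By Proposition \ref{far}(4), the only singular points of $M_{t_0}$ are those
of $X_{t_0}$. Their local group is $\Z/3\Z$.

We call the marked curves and the nodes of $X_t$ its \emph{strata}. By
Proposition \ref{far}, their $\rho$-neighbourhoods in $M_t$ are embedded tubes
and balls without singular points. Distinct nodes are more than $R$ apart, and
so are a node and a marked curve not containing it, because no three sides of
$P$ or $Q$ are pairwise consecutive. Moreover:
\begin{equation}\label{near}
\begin{minipage}{0.85\textwidth}
\emph{a point of $M_t$ within $r\leq\rho$ of two distinct strata is within $2r$
of a node contained in both.}
\end{minipage}
\end{equation}
Indeed, it remains to consider two curves. Their lifts near the point meet
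orthogonally. The nearest point projection onto one lift is $1$-Lipschitz and
collapses the other to the intersection point, which gives the bound $2r$.

\emph{Edges.} Let $\Lambda\subset\Gamma^\sigma$ be the stabilizer of a mirror
above $C_e$. By Proposition \ref{far}(3) it acts on
$\C^{m,1}=\C^{1,1}\oplus\C^{m-1}$ through the first summand only. Put
$M_e=\Lambda\backslash\HH^m$. The group $U(m-1)$ acts isometrically on $M_e$,
fixing the \emph{core} $C_e$. Assign two different coordinate lines of
$\C^{m-1}$ to the two faces $t\supset e$. They define totally geodesic complex
surfaces $P_{e,t}\subset M_e$ containing the core.

For both faces there is a holomorphic isometry $\iota^0_{e,t}$ from the
$\rho$-tube about $C_e$ in $M_t$ onto the $\rho$-tube about the core of $M_e$,
which is the identity on $C_e$ and takes $X_t$ into $P_{e,t}$. Here we use that
the two copies of $C_e$ were identified by an element of $\Gamma^+$, whose lifts
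to $\widehat\Gamma$ normalize the lift of $\Gamma^\sigma$.

\emph{Vertices.} Write $\C^{m,1}=\C^{0,1}\oplus\C^m$ and put $M_v=\HH^m$, with
the point $\C^{0,1}$ as its core. There are at most $6\leq m$ edges $e$ at $v$.
Identify their tangent lines $T_{y_v}C_e$ unitarily with different coordinate
lines of $\C^m$. For each face $t\ni v$ this identifies $T_{y_v}X_t$ with a
coordinate plane, which defines a totally geodesic complex surface
$P_{v,t}\subset M_v$. Extend this identification to a holomorphic isometry
$\iota_{v,t}$ from the $\rho$-ball about $y_v$ in $M_t$ onto the $\rho$-ball
about the core of $M_v$.

When $s$ is an edge or a vertex, write a point $q\in M_s$ as $[Z,U]$, according
to the above splitting, with $\langle Z,Z\rangle+|U|^2=-1$. If $P_L\subset M_s$
is the submanifold defined by a subspace $L$ of the second summand, then
\begin{equation}\label{sinh}
\sinh\dist(q,P_L)=|U_{L^\perp}|,
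\end{equation}
where $U_{L^\perp}$ is the component of $U$ orthogonal to $L$.

\subsection{Slowly twisted transition maps}

The maps $\iota^0_{e,t}$ and $\iota_{v,t}$ need not be compatible. We correct
the former.

Let $v$ be an endpoint of $e$. As $v$ has degree at least $3$, the two faces
containing $e$ have different second edges at $v$. So in $M_v$, as in $M_e$, the
normal lines to $C_e$ in these two faces are orthogonal. Consequently there is
a holomorphic isometry $\iota_{v,e}$ from the $\rho$-ball about $y_v$ in $M_e$
onto the $\rho$-ball about the core of $M_v$, such that
$\iota_{v,e}\circ\iota^0_{e,t}$ agrees with $\iota_{v,t}$ on $X_t$ for both
faces $t\supset e$.

The isometry $\iota_{v,e}^{-1}\circ\iota_{v,t}\circ(\iota^0_{e,t})^{-1}$ fixes
$P_{e,t}$ pointwise. It is therefore the restriction of an element $\exp A_v$ of
the subgroup $U(m-2)\subset U(m-1)$ fixing $P_{e,t}$, where $\|A_v\|\leq\pi$.
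Fix a smooth function $\phi$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $q\in M_e$, with nearest point $\bar q\in C_e$, put
$\phi_v(q)=\phi(\dist(\bar q,y_v)/\rho)$. The discs of radius $2\rho$ about the
two nodes $y_v,y_{v'}$ of $C_e$ are embedded and disjoint. Define
\[
\Phi(q)=\exp\big(\phi_v(q)A_v+\phi_{v'}(q)A_{v'}\big)\cdot q,
\qquad \iota_{e,t}=\Phi\circ\iota^0_{e,t}.
\]
We record three properties of these maps.

(a) For each edge or vertex $s$ of $t$, the map $\iota_{s,t}$ is a
diffeomorphism from the $\rho$-neighbourhood of the corresponding stratum in
$M_t$ onto that of the core of $M_s$. It takes the distance to the stratum to
the distance to the core, and it takes $d_t$ to the distance to $P_{s,t}$.

(b) For $v\in e\subset t$, the map $\iota_{e,t}$ is an isometry between the
$\rho$-balls about $y_v$, and there $\iota_{v,t}=\iota_{v,e}\circ\iota_{e,t}$.

(c) For fixed $D$, the tensor $\iota_{e,t}^*g_e-g_t$ tends to zero with all its
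derivatives as $\rho\to\infty$, uniformly on the $4D$-tube about $C_e$.

The first two are clear from the definition. For (c), note that the derivatives
of $\phi_v$ and $\phi_{v'}$ of each positive order are $O(1/\rho)$ on this tube.
So on each unit ball centred in the tube, $\Phi$ is an element of $U(m-2)$
composed with a map which tends smoothly to the identity.

From now on, $\rho=\rho(D)$ is so large that the tensors in (c) have $C^D$-norm
less than $1/D$.

\subsection{Gluing}

Let $U_t=\{d_t<D\}\subset M_t$. For $p\in U_t$ and $p'\in U_{t'}$ with
$t\neq t'$, we say that $p$ and $p'$ are \emph{related through $s$} if $s$ is a
common edge or vertex of $t$ and $t'$, and $\iota_{s,t}(p)=\iota_{s,t'}(p')$. We
write $p\sim p'$ if they are equal or related through some $s$.

\begin{lemma}\label{glue}
Related points are always related through a cell whose stratum is within $2D$
of them. The relation $\sim$ is an equivalence relation, and
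$N=\big(\coprod_tU_t\big)/\!\sim$ is a Hausdorff orbifold in which each $U_t$ is
embedded as an open set.
\end{lemma}

\begin{proof}
Let $q=\iota_{s,t}(p)=\iota_{s,t'}(p')$. It is within $D$ of both $P_{s,t}$ and
$P_{s,t'}$, which are defined by coordinate subspaces. By \eqref{sinh}, the
hyperbolic sine of its distance to their intersection is less than
$\sqrt2\sinh D$, so this distance is less than $2D$. If the intersection is the
core, the first claim holds. Otherwise $s$ is a vertex, and $t,t'$ share an edge
$e$ at $s$. By (b) the points are then related through $e$, and in $M_e$ the
intersection is the core.

Suppose that $p,p'$ are related through $s$, and $p',p''$ through $s'$, both
strata being within $2D$ of $p'$. If $s=s'$, the three points have the same image
in $M_s$. If not, then by \eqref{near} the point $p'$ is within $4D$ of a node
$y_v$, where $v$ belongs to $s$ and $s'$. By (b) the three points have the same
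image in $M_v$. In both cases $p\sim p''$; when $p$ and $p''$ belong to the same
$U_t$ they are equal, by injectivity of the maps $\iota$.

The gluing maps are diffeomorphisms between open sets without singular points.
The relation is closed by the first claim, since $2D<\rho$. The remaining
assertions follow.
\end{proof}

The union of the $X_t$ in $N$ is $Y$. We regard $d_t$ as a function on the open
set $U_t\subset N$.

Let $\psi(r)=\phi(r-2D+1)$, which is $1$ for $r\leq 2D$ and $0$ for
$r\geq 2D+1$ (we extend $\phi$ by $1$ to negative arguments). On $U_t$ put
\[
g=g_t+\sum_{e\subset t}\psi\big(\dist(\cdot,C_e)\big)\,
\big(\iota_{e,t}^*g_e-g_t\big).
\]
By (b) the summands vanish on the $\rho$-balls about the nodes, so by
\eqref{near} their supports are disjoint. Thus $g=\iota_{s,t}^*g_s$ within $2D$
of the stratum of $s$, for each edge or vertex $s$ of $t$. By Lemma \ref{glue},
these formulas define a tensor $g$ on $N$. By (c), for large $D$ it is a
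Riemannian metric with sectional curvature in $(-4-\varepsilon,-1+\varepsilon)$.
Each $X_t$ is still totally geodesic, as it is the fixed set of the isometry of
$(U_t,g)$ given by $-1\in U(m-2)$.

The next lemma shows that a single model sees all the functions $d_t$ near a
given point. We set $\iota_{t,t}={\rm id}$ and $P_{t,t}=X_t$, and we call $X_t$
the core of $M_t$.

\begin{lemma}\label{chart}
Let $p\in U_t$ with $d_t(p)<D-2$. There is a cell $s\subset t$ such that
$\iota_{s,t}^{-1}$ identifies the ball $\mathcal B\subset M_s$ of radius $2$
about $\iota_{s,t}(p)$ with a subset of $U_t$, and:
\begin{enumerate}
\item a point $q\in\mathcal B$ lies in $U_{t'}$ if and only if $s\subset t'$ and
$\dist(q,P_{s,t'})<D$, and in that case this distance is $d_{t'}(q)$;
\item on $\mathcal B$, the tensor $g-g_s$ tends smoothly to zero as
$D\to\infty$, uniformly in $p$.
\end{enumerate}
\end{lemma}

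\begin{proof}
Take $s=v$ if $p$ is within $9D$ of a node $y_v$. Otherwise take $s=e$ if $p$ is
within $3D$ of a marked curve $C_e$, and take $s=t$ in the remaining case.
Everything follows from (a), (b) and (c), except the necessity of the condition
in (1). So suppose that a point of $\iota_{s,t}^{-1}(\mathcal B)$ is related to
a point of $U_{t'}$ through a cell $s'$ whose stratum is within $2D$ of it. We
must show that they are related through $s$.

The case $s=t$ cannot occur, since $3D-2>2D$. If $s=e$ and $s'\neq e$, then by
\eqref{near} our point is within $8D$ of a node of $C_e$. By (b), $p$ is within
$8D+2<9D$ of that node, which was excluded. If $s=v$, then $v\in s'$ by
\eqref{near}, and (b) shows that the points are related through $v$.
\end{proof}

\subsection{An almost horospherical boundary}

Fix a smooth function $\beta:\R\to[0,\infty)$ with $\beta(0)=1$, with $\beta'<0$
on $(-\infty,1)$, and with $\beta=0$ on $[1,\infty)$. Put
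\[
F=\sum_t\beta\big(d_t-\tfrac D2\big),\qquad W=\{F\geq1\},\qquad
\Sigma=\{F=1\}.
\]
Each summand has compact support in $U_t$ and is extended by zero. So $F$ is
continuous on $N$ and smooth outside $Y$. The set $W$ is compact and contains
all the tubes $\{d_t\leq D/2\}$.

\begin{lemma}\label{pione}
The set $\Sigma$ is a closed connected smooth hypersurface bounding $W$, and
$\pi_1(\Sigma)\to\pi_1(W)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\delta=\min_td_t$. At a point outside $Y$ with $\delta<D-2$, consider the
model $M_s$ given by Lemma \ref{chart} and the vector pointing radially away
from its core. By \eqref{sinh}, all the functions $d_t$ defined at this point
have positive derivative along this vector. A partition of unity gives a vector
field $\xi$ on $N\setminus Y$ such that $\xi d_t>0$ wherever $d_t\leq D/2+1$.

On $W\setminus Y$ we have $\xi F<0$, so $\Sigma$ is a regular level. Along the
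flow of $\xi$ in $W$ the function $\delta$ increases. So a forward trajectory
stays in a compact subset of $W\setminus Y$ until it meets $\Sigma$, which it
does transversally and in finite time. Hence $W\setminus Y$ deformation retracts
onto $\Sigma$. Similarly, every backward trajectory enters the connected set
$\{\delta\leq D/2\}$, so $W$ is connected.

Finally, $Y$ is a finite union of compact suborbifolds of real codimension
$2m-4\geq3$. By general position, removing it changes neither the connectedness
nor the orbifold fundamental group of $W$.
\end{proof}

\begin{lemma}\label{horosphere}
Let $D\to\infty$ along a sequence, and choose a point $p\in\Sigma$ for each $D$.
Lift the ball of Lemma \ref{chart} about $p$ to $\HH^m$, and move its centre to
a fixed point $o$ by a holomorphic isometry. Along a subsequence, the metrics
$g$ converge smoothly to that of $\HH^m$, and the hypersurfaces $\Sigma$
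converge smoothly to a horosphere through $o$, with $W$ on the side of the
horoball.
\end{lemma}

\begin{proof}
The assertion about the metrics is Lemma \ref{chart}(2). On the ball we have
\[
F=\sum_j\beta\big(\dist(\cdot,P_j)-\tfrac D2\big),
\]
where the $P_j\subset\HH^m$ are at most six totally geodesic complex surfaces
with a common point. Since $F(o)=1$, they are all at distance at least $D/2$
from $o$. A convex set far from $o$ is seen from $o$ under a small angle. So,
along a subsequence, all the $P_j$ converge to the same point at infinity. Let
$b$ be the Busemann function of this point, with $b(o)=0$. Then
$\dist(\cdot,P_j)-\dist(o,P_j)$ tends to $b$ locally uniformly.

This convergence is smooth. Indeed, $\cosh^2\dist(\cdot,P_j)$ is a Hermitian form
evaluated on the unit representative of a point. So the functions
$\cosh^2\dist(\cdot,P_j)/\cosh^2\dist(o,P_j)$, which tend to $e^{2b}$, lie in a
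fixed finite dimensional space of smooth functions.

We may assume that $\dist(o,P_j)-D/2$ tends to some $c_j\in[0,\infty]$. Then $F$
tends smoothly to $\sum_j\beta(b+c_j)$. This sum is $1$ at $b=0$, so some $c_j$
is less than $1$, and the derivative with respect to $b$ is negative there.
Hence $\{F\geq1\}$ tends smoothly to $\{b\leq0\}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{open}}

In horospherical coordinates, $\HH^m$ is the product of $\R$ and the Heisenberg
group $\mathcal N$, with the metric $dr^2+e^{2r}h_0+e^{4r}\theta^2$. Here
$\theta$ is the left-invariant contact form and $h_0$ is the pull-back of the
Euclidean metric of $\C^{m-1}$. The horosphere $r=0$ has first and second
fundamental forms $h_0+\theta^2$ and $h_0+2\theta^2$.

We need to pass from this metric to an exponentially warped product while
keeping the pinching. For related metrics see \cite{EH,Mi}. The computation is
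given at the end of this subsection.

\begin{lemma}\label{model}
There are $r_1>1$ and a smooth function $\nu:[0,\infty)\to(0,\infty)$, equal to
$e^{2r}$ on $[0,1]$ and to a multiple of $e^r$ on $[r_1,\infty)$, such that
$dr^2+e^{2r}h_0+\nu(r)^2\theta^2$ has sectional curvature in
$[-4-\frac\varepsilon2,-1+\frac\varepsilon2]$, and the slice $r=r_1$ has
intrinsic sectional curvature in $[-\frac\varepsilon2,\frac\varepsilon2]$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{open}]
By Lemma \ref{horosphere}, for large $D$ the outward normal exponential map of
$\Sigma$ is an immersion on $[0,1]\times\Sigma$. It pulls $g$ back to a metric
$dr^2+g_r$. Let $\kappa$ be the second fundamental form of $\Sigma$ minus $g_0$.
Choose a cut-off function $\chi(r)$, equal to $0$ near $0$ and to $1$ for
$r\geq\frac12$, and put on $[0,\infty)\times\Sigma$ the tensor
\[
\hat g=dr^2+(1-\chi)\,g_r+\chi\,\big(e^{2r}(g_0-\kappa)+\nu^2\kappa\big).
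\]
Let $\widehat W$ be the union of $(W,g)$ and this cylinder.

In the limit of Lemma \ref{horosphere}, the tensors $g_0-\kappa$, $\kappa$ and
$g_r$ tend smoothly to $h_0$, $\theta^2$ and $e^{2r}h_0+e^{4r}\theta^2$. So for
$0\leq r\leq r_1$ the tensor $\hat g$ tends to the metric of Lemma \ref{model}.
This holds along a subsequence of any sequence of base points. Therefore, for
$D$ large, $\hat g$ is a Riemannian metric with curvature in
$(-4-\varepsilon,-1+\varepsilon)$ on all of $[0,r_1]\times\Sigma$, and the slice
$r=r_1$ has intrinsic curvature in $(-\varepsilon,\varepsilon)$. We fix such a
$D$.

For $r\geq r_1$ we have $\hat g=dr^2+e^{2r}h$, with $h$ independent of $r$. The
intrinsic curvatures of the slices decrease in absolute value, so the formulas
for warped products show that the curvature there lies in
$(-1-\varepsilon,-1+\varepsilon)$. With Lemma \ref{pione} this proves the
curvature bounds and (2).

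The singular points of $\widehat W$ are those of $X_{t_0}$. A finite orbifold
covering of $\widehat W$ pulls back to a finite covering of $Y$, and the local
group at $y_0$ acts on the fibre through $\tilde z$. By Proposition
\ref{teardrop} this action is trivial. This proves (1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{model}]
Put $a=\nu'/\nu$ and $k=\nu e^{-2r}$, so that $k'=(a-2)k$. Use an orthonormal
frame consisting of $\partial_r$, a unit vector $Z$ tangent to the centre of
$\mathcal N$, and rescaled left-invariant vector fields $V$ in $\ker\theta$. Let
$J$ be the complex structure on $\ker\theta$. Up to the sign of $Z$, the
non-zero brackets are
\[
[\partial_r,V]=-V,\qquad[\partial_r,Z]=-aZ,\qquad
[V,V']=2k\langle JV,V'\rangle Z.
\]
So the components of the curvature tensor are polynomials in $a,a',k$, and the
intrinsic curvature of a slice is $O(k^2)$. We evaluate these polynomials on two
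segments, both with $a'=0$.

If $k=0$ and $1\leq a\leq2$, the curvature operator is diagonal, with
eigenvalues $-1$, $-a$ and $-a^2$. So the sectional curvatures lie in $[-4,-1]$.

Let $a=2$ and $0\leq k\leq1$. Any plane has an orthonormal basis of the form
$\alpha\partial_r+\gamma Z+V$ and $\alpha'\partial_r+V'$, with
$V,V'\in\ker\theta$. Put $\omega=\langle JV,V'\rangle$. By the Riccati, Codazzi
and Gauss equations, the components of the curvature tensor which involve
$\partial_r$ twice are independent of $k$, those which involve it once are
proportional to $k$, and the others are affine in $k^2$. The curvature $K$ of
the plane is thus determined by its values at $k=0$ and $k=1$. At $k=0$ the
previous case gives $-K=1+3\alpha'^2\gamma^2+\gamma^2|V'|^2$. At $k=1$ we have
the complex hyperbolic metric, and $-K=1+3(\alpha'\gamma\pm\omega)^2$. Hence
\[
-K=1+3(\alpha'\gamma\pm k\omega)^2+(1-k^2)\gamma^2|V'|^2\geq1 .
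\]
Since $|\omega|\leq|V||V'|$, the Cauchy--Schwarz inequality gives
\[
(\alpha'\gamma\pm k\omega)^2\leq(\gamma^2+|V|^2)(\alpha'^2+k^2|V'|^2)
\leq1-(1-k^2)|V'|^2 ,
\]
so that $-K\leq4$.

Now take a small $\mu>0$, and let $a$ be a smooth non-increasing function with
$|a'|\leq\mu$, chosen as follows. It equals $2$ on $[0,1]$, where $k=1$. It then
decreases to $2-\mu$ and keeps this value until $k\leq\mu$. Finally it decreases
to $1$, and it equals $1$ on $[r_1,\infty)$. The triple $(a,a',k)$ stays within
$2\mu$ of the two segments. For $\mu$ small enough, the corresponding $\nu$ has
the required properties.
\end{proof}

\section{Closed orbifolds}\label{closing}

\subsection{Preliminaries on hyperbolization}

We use the following form of Riemannian hyperbolization.

\begin{theorem}[Ontaneda]\label{ontaneda}
Let $(\Sigma,h)$ be a closed connected Riemannian manifold which bounds a
compact smooth manifold, and assume that the Whitehead group
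$\Wh(\pi_1(\Sigma))$ vanishes. Let $\varepsilon>0$. Then, for arbitrarily large
$r_0$, there is a compact Riemannian manifold $W'$ with sectional curvature in
$(-1-\varepsilon,-1+\varepsilon)$, whose boundary has a collar isometric to
$\big([r_0,r_0+1]\times\Sigma,\ dr^2+e^{2r}h\big)$, with
$\partial W'=\{r_0\}\times\Sigma$.
\end{theorem}

The manifold $W'$ is the smoothed hyperbolization of a manifold with one
singular point of link $\Sigma$, with a ball about that point removed. It is
constructed in the proof of Theorem A of \cite{On} and of its addendum; see
\cite[Section 11]{On2}. There $\Sigma$ is almost flat, but this serves only to
ensure the vanishing of the Whitehead group and to provide a cusp to attach
along the collar. The construction is discussed for general $\Sigma$ in
\cite{Be}. The idea of attaching a compact convex piece instead of a cusp
appears in \cite{NP}.

\subsection{Proof of Theorem \ref{main}}

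Let $n=2m$, and let $\widehat W$ and $\Sigma$ be given by Theorem \ref{open}. We
check the two hypotheses of Theorem \ref{ontaneda}.

Remove small balls about the singular points from the compact part of
$\widehat W$. This gives a cobordism from $\Sigma$ to a union of lens spaces
$S^{2m-1}/(\Z/3\Z)$. These are odd dimensional homology spheres modulo $2$, so
their Stiefel--Whitney numbers vanish. By Thom's theorem $\Sigma$ bounds.

A complete Riemannian orbifold of non-positive curvature is the quotient of a
Hadamard manifold by its orbifold fundamental group
\cite[Chapter III.$\mathcal G$]{BH}. The complement of the end $r>r_1$ in
$\widehat W$ is compact, negatively curved and has convex boundary. So
$G=\pi_1(\widehat W)\cong\pi_1(\Sigma)$ is a hyperbolic group, and it satisfies
the $K$-theoretic Farrell--Jones conjecture by \cite{BLR}. Every non-trivial
finite subgroup of $G$ has order $3$ and fixes exactly one point. Hence it is a
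maximal finite subgroup and is its own normalizer. For such a group the
conjecture identifies $\Wh(G)$ with the direct sum of the Whitehead groups of
the maximal finite subgroups, taken up to conjugacy \cite[Thm.~5.1]{DL}. As
$\Wh(\Z/3\Z)=0$, we get $\Wh(G)=0$.

Apply Theorem \ref{ontaneda} with $r_0>r_1$, and replace the part $r\geq r_0$ of
$\widehat W$ by $W'$, which we may take connected. We obtain a closed Riemannian
orbifold with the same singular points as $\widehat W$ and with curvature in
$(-4-\varepsilon,-1+\varepsilon)$. Starting from a smaller $\varepsilon$ and
rescaling, we get curvature in $[-4-\varepsilon,-1]$. As recalled above, this
orbifold is $\Pi\backslash H$, for a Hadamard manifold $H$ and a discrete
cocompact group of isometries $\Pi$, and its local groups embed in $\Pi$.

By Theorem \ref{open}(1), one of these local groups dies in all finite quotients
of $G$. Its embedding in $\Pi$ factors through $G$, so it also dies in all finite
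quotients of $\Pi$. It is therefore contained in every finite index subgroup of
$\Pi$. \qed

\subsection{Proof of Corollary \ref{noquotient}}

The manifold $H$ is irreducible, being negatively curved. Its isometry group
contains a lattice, so it satisfies the duality condition. By a theorem of
Eberlein \cite{Eb}, either such a manifold is symmetric or its isometry group is
discrete. In the first case Selberg's lemma would apply to $\Pi$, contrary to
Theorem \ref{main}. So ${\rm Isom}(H)$ is discrete. Every cocompact subgroup of
${\rm Isom}(H)$ then has finite index in it, and meets $\Pi$ in a finite index
subgroup. It therefore contains an element of order $3$, and does not act
freely. \qed

\end{document}
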